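\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Zd}{Z_{\rm dum}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\OPT}{OPT}

\begin{document}
\title{Maximum Weight Matroid Intersection with\\ $\tO(n\sqrt{r\log W})$ Independence Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of independence queries needed to find a maximum-weight common independent set of two matroids. Let $n$ be the number of elements, $r$ the smaller of the two ranks, and $W$ the largest of the integer weights. We give a randomized algorithm that always finds an optimal solution and makes $\tO(n\sqrt{r\log(2W)})$ queries in expectation, improving the $\tO(nr\log W)$ bound of Ene and Nguyen. The same algorithm makes $\tO(nr)$ queries in expectation however large the weights are. On unweighted instances it improves the previous bound of $\tO(nr^{3/4})$ to $\tO(n\sqrt r)$.
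\end{abstract}

\section{Introduction}

An instance of maximum weight matroid intersection consists of two matroids $M_1,M_2$ on a ground set $E$ and weights $w\colon E\to\mathbb Z$. The task is to find a heaviest set that is independent in both. We access the matroids through independence oracles and count the queries. We write $n=|E|$, $r$ for the smaller of the two ranks, and $W$ for the largest weight. The notation $\tO$ hides a fixed power of $\log n$ and no dependence on $W$.

The classical algorithms either augment along shortest paths, using $O(nr^2)$ queries \cite{bcg}, or scale the weights \cite{fz,si}. The cutting plane method of Lee, Sidford and Wong \cite{lsw} uses $\tO(n^2\log W)$ queries. Ene and Nguyen \cite{en} recently lowered this to $\tO(nr\log W)$. For unweighted instances, a sequence of papers \cite{clssw,nguyen,bbmn,blikstad} reached $\tO(nr^{3/4})$. With the stronger rank oracle, $\tO(n\sqrt r)$ queries suffice without weights \cite{clssw} and $\tO(nr^{3/4}\log W)$ with weights \cite{tu}. Nearly linear bounds are known for $(1-\varepsilon)$-approximation \cite{bt,hk,terao}, but their dependence on $\varepsilon$ is too large to give faster exact algorithms directly. We replace the factor $r\log W$ of \cite{en} by its square root. Table~\ref{tab} compares the bounds.

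\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Regime & Independence queries & Guarantee & Reference\\
\hline\hline
Weighted, strongly polynomial & $O(nr^2)$ & Deterministic & \cite{bcg}\\
Weighted, weakly polynomial & $\tO(n^2\log W)$ & Randomized & \cite{lsw}\\
Weighted, weakly polynomial & $\tO(nr\log W)$ & Randomized & \cite{en}\\
Weighted, pseudopolynomial & $\tO(nr^{3/4}W)$ & Randomized & \cite{hkk,blikstad}\\
Unweighted & $\tO(nr^{3/4})$ & Randomized & \cite{blikstad}\\
\hline
Weighted, weakly polynomial & $\tO(n\sqrt{r\log(2W)})$ & Randomized & \textbf{This work}\\
Weighted, independent of $W$ & $\tO(nr)$ & Randomized & \textbf{This work}\\
\hline
\end{tabular}
\caption{Query bounds for exact matroid intersection.}\label{tab}
\end{table}

\begin{thm}\label{thm:main}
There is a randomized algorithm that always returns a maximum-weight common independent set, and whose expected number of independence queries is
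\[
\tO\Bigl(n\sqrt{r\cdot\min\{r,\log(2W)\}}\Bigr).
\]
\end{thm}

For polynomially bounded weights this is $\tO(n\sqrt r)$, the bound that \cite{clssw} obtain for unweighted instances with rank queries. The hidden power of $\log n$ is large and we have not optimized it. We do not know whether the factor $\sqrt r$ is necessary.

\subsection{Algorithm overview}

We draw one random vector $\xi$, with entries of order one for this overview, and follow the common basis that maximizes $tw+\xi$ as $t$ grows. A scaling phase doubles $t$. Since the same $\xi$ is used throughout, all phases share one budget: the $\xi$-weight of the optimum only decreases, by $\tO(r)$ in total. It follows that $J\le r$ phases can be cut into about $\sqrt{rJ}$ intervals, in each of which the optimum stays nearly optimal for the objective at the start of the interval. This count parallels the adaptive cooling schedules of \cite{svv}. Following a parametric optimum of a perturbed instance is familiar from the shadow vertex method \cite{st}.

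We want to cross such an interval with $\tO(n)$ queries, although the optimum may change many times inside it. The \emph{margin} of an element is the loss incurred by forcing it into or out of the optimum. Only elements of small margin can change soon. As in the isolation lemma \cite{mvv}, an element has margin at most $h$ with probability $O(h)$. Our procedure keeps the half of the elements with the smallest margins, freezes the rest, calls itself twice, and then finds how far its answer remains valid. Recursion on minors in this style was used for offline spanning tree problems by Eppstein \cite{eppstein}. The cost is nearly linear by construction, and the analysis consists of bounding the number of top-level calls (Sections~\ref{sec:phase} and~\ref{sec:analysis}).

The procedure has to test optimality and estimate margins on $m$ elements with $\tO(m)$ queries. These are shortest path problems in the exchange graph, and we solve them in Section~\ref{sec:search} by adapting several graph techniques. We use the path covers of Haeupler, Jiang and Saranurak \cite{hjs25} (see also \cite{li}), and construct them from distance computations in the manner of \cite{abc}. Covers at small scales give the distances needed for the next scale, as in \cite{hjs26}. Approximate distances tell us which vertices an exact search is about to reach, as in low-energy BFS \cite{cdhp,gt24}. Negative lengths are handled following \cite{bnw,hjs25}.

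Finally, for very large weights we skip the phases in which nothing can happen, in the spirit of strongly polynomial flow algorithms \cite{gt89}. In expectation, only $\tO(r)$ phases make any queries.

\section{Preliminaries}

\subsection{Matroid facts}

We write $f(S)=\sum_{e\in S}f(e)$, $S+e=S\cup\{e\}$ and $S-e=S\setminus\{e\}$. For bases $X,Y$ of a matroid we use the following standard facts \cite[Chapters 39--40]{schrijver}.
\begin{itemize}
\item[(F1)] There is a bijection $x\mapsto e_x$ from $X\setminus Y$ to $Y\setminus X$ such that each $X-x+e_x$ is a basis.
\item[(F2)] If $X$ is an $f$-maximum basis, then for each $k$ the $k$th largest value of $f$ on $X$ is at least the $k$th largest value of $f$ on $Y$.
\item[(F3)] For $e\notin X$ and $S\subseteq X$, the set $(X\setminus S)+e$ is independent if and only if $X-x+e$ is a basis for some $x\in S$. Hence, for any ordering of $S$, binary search finds the first such $x$, or shows that there is none, with $O(\log n)$ queries \cite{clssw,nguyen}.
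\end{itemize}

\subsection{Reduction to common bases}

We discard the elements of negative weight and assume $r,W\ge1$. As in \cite[Section 2.2]{en}, we add a set $\Zd$ of $r$ dummy elements of weight zero. In each new matroid, a set is independent if it has at most $r$ elements and its non-dummy part was independent. Then $\Zd$ is a common basis, $n$ at most doubles, and it suffices to find a maximum-weight common basis.

Frank and Tardos \cite{ft} compute in polynomial time an integer vector $w'$ with $\|w'\|_\infty\le2^{O(n^3)}$ such that $w'\cdot z$ and $w\cdot z$ have the same sign for all $z\in\{0,\pm1\}^E$. We use whichever of $w,w'$ has the smaller maximum, so we may assume $\log W=O(n^3)$.

The \emph{fallback} is the $O(nr^2)$-query algorithm of \cite{bcg}. We assume that $n$ exceeds a sufficiently large constant, and run the fallback otherwise.

\subsection{Weight splittings and the exchange graph}

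Let $X$ be a common basis and $c=p+q$ a splitting of an objective $c$. The \emph{exchange graph} $G_X$ has vertex set $E$ and, for $x\in X$ and $e\notin X$, the arcs
\begin{align*}
x\to e&\quad\text{of length }p(x)-p(e),\quad\text{if $X-x+e$ is a basis of }M_1,\\
e\to x&\quad\text{of length }q(x)-q(e),\quad\text{if $X-x+e$ is a basis of }M_2.
\end{align*}
Replacing $(p,q)$ by $(p+\phi,q-\phi)$ adds $\phi(u)-\phi(v)$ to the length of each arc $u\to v$. Thus cycle lengths depend only on $c$. A potential $\phi$ is \emph{feasible} for a graph if this change makes all its lengths nonnegative.

For $U\subseteq E$, we say that $X$ is \emph{$c$-optimal on $U$} if it maximizes $c$ over the common bases $Y$ with $X\triangle Y\subseteq U$. Contracting $X\setminus U$ and restricting to $U$ gives two matroids whose exchange graph is $G_X[U]$. The usual optimality criterion therefore reads as follows.

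\begin{prop}[Optimality; {\cite{frank}, \cite[Section 41.3]{schrijver}}]\label{prop:opt}
$X$ is $c$-optimal on $U$ if and only if $G_X[U]$ has no negative cycle. If all arcs of $G_X$ are nonnegative, then $X$ is $p$-maximum in $M_1$ and $q$-maximum in $M_2$.
\end{prop}

In the second case we call $(p,q)$ an \emph{optimal splitting}. If $X$ is $c$-optimal on $U$, the \emph{margin} of $e\in U$ is
\[
\mu^U(e)=\min\{c(X)-c(Y): Y\text{ a common basis},\ e\in X\triangle Y\subseteq U\},
\]
where $\min\varnothing=\infty$.

\begin{lem}[Margins are cycle lengths]\label{lem:margin}
$\mu^U(e)$ is the least length of a cycle through $e$ in $G_X[U]$.
\end{lem}
\begin{proof}
By (F1) in both matroids, $X\triangle Y$ is partitioned into cycles of total length $c(X)-c(Y)$. None is negative, so the one through $e$ has length at most $c(X)-c(Y)$.

Conversely, suppose a cycle through $e$ has length less than $g$. Lower $c(e)$ by $g$ if $e\in X$, and raise it by $g$ otherwise. The cycle becomes negative, so some $Y$ with $X\triangle Y\subseteq U$ becomes better than $X$. This forces $e\in X\triangle Y$ and $c(X)-c(Y)<g$.
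\end{proof}

\section{The main algorithm}\label{sec:main}

\textbf{The perturbation.} Set
\[
T=2n^{10},\qquad \rho=n^7T^2,\qquad \lambda=\lceil4\log_2n\rceil+1,\qquad R=\lambda\rho,\qquad \Delta=2rR/T.
\]
Independently for each $e$, draw $u_e$ uniformly from $\{0,\dots,\rho-1\}$ and, independently, $g_e\in\{0,\dots,\lambda-1\}$ with $\Pr[g_e\ge k]=2^{-k}$ for $k<\lambda$. Let $\xi(e)=\rho g_e+u_e$, increased by $R$ if $e\in\Zd$. Then $0\le\xi<2R$, and $\Zd$ is the unique $\xi$-optimal common basis.

Each value of $\xi(e)$ has probability at most $1/\rho$. Outside the top $\rho$ values, which together have probability at most $n^{-4}$, increasing a value by $\rho$ at most halves its probability. So for every $\theta$,
\begin{equation}\label{eq:tail}
\Pr[\xi(e)\ge\theta]\le2\Pr[\xi(e)\ge\theta+\rho]+n^{-4}\le\tfrac2\rho\,\Ex[(\xi(e)-\theta)^+]+n^{-4}.
\end{equation}

\textbf{The phases.} Let $\beta=\lceil\log_2(W+1)\rceil$, $\hat w=w/2^\beta$, and $J=\beta+\lceil\log_2(2rR)\rceil=O(n^3)$. For $0\le j\le J$ and integer \emph{times} $T\le\tau\le2T$, define
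\[
w_j=\lfloor2^j\hat w\rfloor,\qquad c_{j,\tau}=\tau w_j+\xi .
\]
Phase $j$ moves from an optimum of $c_{j,T}$ to an optimum of $c_{j+1,T}$. We have $c_{0,T}=\xi$. Also $w_J=2^{J-\beta}w$ with $2^{J-\beta}\ge2rR$, so every $c_{J,T}$-optimal common basis is $w$-optimal.

\textbf{The state.} The algorithm stores a common basis $X$, a splitting $\hat w=p+q$, and an explicit digraph $H$ whose arc lengths are given by the same formulas as those of $G_X$. At the start of phase $j$,
\begin{equation}\label{eq:inv}
G_X\subseteq H,\quad\text{and every arc of $H$ has $(p,q)$-length at least }-R2^{-j}.
\end{equation}
The graph $H$ is built as the \emph{envelope} of $(X,p,q)$. The envelope contains $x\to e$ whenever $G_X$ has an arc $x'\to e$ with $p(x')\le p(x)$. It contains $e\to x$ whenever $G_X$ has an arc $e\to x'$ with $q(x')\le q(x)$. Here $x\in X$ and $e\notin X$. By (F3), the envelope costs $O(n\log n)$ queries. Each of its arcs is at least as long as some arc of $G_X$.

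\textbf{Subroutines.} During phase $j$, call a set $Y$ \emph{admissible} if it is a common basis with $w_j(Y)\ge w_j(X)$. Section~\ref{sec:search} proves the next statement.

\begin{prop}[Optimality test with margins]\label{prop:test}
There is a number $\kappa=O(\log^3n)$, $\kappa\ge1$, with the following property. Assume \eqref{eq:inv}. Let $c=c_{j,\tau}$, or let $c=c_{j+1,T}$ and $\tau=2T$. A procedure $\textsc{Test}(U,c,Y)$ decides without error, using $\tO(|U|+1)$ expected queries, whether $Y$ is admissible and $c$-optimal on $U$. If so, it also returns
\begin{enumerate}
\item a splitting $c=p'+q'$ that makes $G_Y[U]$ nonnegative and has $\|p'-\tau2^jp\|_\infty\le n^{O(1)}$;
\item estimates $0\le\hat\mu(e)\le\mu^U(e)$ for $e\in U$, such that $\mu^U(e)\le\kappa\hat\mu(e)$ whenever $\hat\mu(e)\le2rR$.
\end{enumerate}
\end{prop}

The other subroutine is \textsc{Advance} (Section~\ref{sec:phase}). Given an admissible optimum at time $a$, it returns admissible optima $Y_a,\dots,Y_b$ for the times $a,\dots,b$, where it chooses $b\in[a,2T]$.

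\begin{algorithm}[tbh]
\caption{Main algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Draw $\xi$. Set $X\gets\Zd$, $(p,q)\gets(\hat w,0)$, $H\gets$ the envelope of $(X,p,q)$.
\For{$j=0,\dots,J-1$}
 \If{$H$, with $2^{-j}$ added to every length, has no negative cycle}\Comment{skip the phase}
  \State Let $\phi(v)\le0$ be the least length of a path ending at $v$ in that graph.
  \State $(p,q)\gets(p+\phi,q-\phi)$.
 \Else\Comment{execute the phase}
  \State Run $\textsc{Test}(E,c_{j,T},X)$. Set $a\gets T$, $Y_a\gets X$.
  \While{$a<2T$}
   \State $(Y_a,\dots,Y_b)\gets\textsc{Advance}(E,2^{\lceil\log_2n\rceil},a,Y_a)$; $a\gets b$.\label{line:call}
  \EndWhile
  \State Run $\textsc{Test}(E,c_{j+1,T},Y_{2T})$, obtaining $(p',q')$.
  \State $X\gets Y_{2T}$; $p\gets p'/(T2^{j+1})$; $q\gets\hat w-p$; $H\gets$ the envelope of $(X,p,q)$.
 \EndIf
\EndFor
\State Run $\textsc{Test}(E,c_{J,T},X)$ and \Return $X\setminus\Zd$.
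\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} is abandoned in favor of the fallback if one of the tests displayed in it fails, or once line~\ref{line:call} has been run $n^2$ times in total.

\begin{lem}[Correctness]\label{lem:state}
Invariant \eqref{eq:inv} holds for every $j\le J$ that is reached, phase $j$ changes $p$ by at most $n^{O(1)}2^{-j}$ in each coordinate, and the output is optimal.
\end{lem}
\begin{proof}
Initially all lengths are at least $-1$. A skipped phase has $\|\phi\|_\infty\le nR2^{-j}$ and leaves all lengths in $H$ at least $-2^{-j}\ge-R2^{-j-1}$. After an executed phase, every coordinate of $T2^{j+1}q-q'=T(2^{j+1}\hat w-w_{j+1})-\xi$ lies in $(-2R,T)$. So all lengths in $G_X$, and hence in its envelope, are at least $-(2R+T)/(T2^{j+1})\ge-R2^{-j-1}$. Proposition~\ref{prop:test} bounds the change in $p$. The last test certifies the output.
\end{proof}

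Call $\xi$ \emph{good} if the following hold for every $c_{j,\tau}$.
\begin{itemize}
\item[(G1)] There is a unique optimal common basis $X_{j,\tau}$, and every other common basis is worse by more than $4rT$.
\item[(G2)] At most two common bases are within $\kappa\Delta$ of the optimum.
\end{itemize}

\begin{lem}[Good perturbations]\label{lem:good}
$\xi$ is good with probability $1-O(n^{-2})$. If it is good, then phase $j$ starts with $X=X_{j,T}$, and no test displayed in Algorithm~\ref{alg:main} fails.
\end{lem}
\begin{proof}
Fix one of the $O(n^3T)$ objectives. If (G1) fails, then for some $e$ the best values with and without $e$ differ by at most $4rT$. Given the other coordinates, this confines $\xi(e)$ to at most $8rT+1$ values. So (G1) fails with probability $O(n^2T/\rho)$.

If (G2) fails, there are elements $e,f$ such that three near-optimal bases have distinct intersections with $\{e,f\}$. Among any three subsets of $\{e,f\}$, two differ only in $e$ and two differ only in $f$. Fix the three subsets and all other coordinates of $\xi$. The best values attainable with these intersections are within $\kappa\Delta$ of each other, which confines each of $\xi(e),\xi(f)$ to a fixed interval of length $2\kappa\Delta$. So (G2) fails with probability $O(n^2(\kappa\Delta/\rho)^2)=O(\kappa^2\lambda^2n^4/T^2)$. A union bound over the objectives gives the first claim.

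The second claim follows by induction on $j$. An executed phase reaches $X_{j,2T}$. The coordinates of $c_{j+1,T}-c_{j,2T}$ are $0$ or $T$, so $X_{j,2T}=X_{j+1,T}$ by (G1). In a skipped phase, (F1) gives $\hat w(Y)\le\hat w(X)+2r2^{-j}$ for every common basis $Y$. Since $\|w_{j+1}-w_j-2^j\hat w\|_\infty\le1$, passing from $c_{j,T}$ to $c_{j+1,T}$ improves $Y$ relative to $X$ by at most $4rT$. By (G1), $X$ remains optimal.
\end{proof}

\section{Searching the exchange graph}\label{sec:search}

In this section $G=G_Y[V]$ for a common basis $Y$ and a set $V$ of $N\ge1$ elements. Lengths are \emph{separable} if $\ell(u,v)=f(u)+f'(v)$ for known functions $f,f'$. The lengths given by a splitting are separable. They remain so after scaling, adding a constant, or applying a potential. All lengths on $G$ below are separable integers.

We work with vertex labels $\delta(v)$. To \emph{relax} an arc $u\to v$ is to replace $\delta(v)$ by $\min\{\delta(v),\delta(u)+\ell(u,v)\}$.

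\begin{lem}[Batched relaxation]\label{lem:relax}
For $P,Q\subseteq V$, all arcs from $P$ to $Q$ can be relaxed simultaneously with $O((|P|+|Q|)\log n)$ queries. The same holds in the reversed graph.
\end{lem}
\begin{proof}
Sort $P$ by $\delta+f$. We need the first in-neighbor of each $v\in Q$ in this order. If $v\notin Y$, use (F3). For $Q\cap Y$, go through $u\in P\setminus Y$ in order, and use (F3) repeatedly to list the out-neighbors of $u$ in $Q\cap Y$ that have not yet been found. Each search finds a new vertex of $Q$ or finishes a vertex of $P$. The reversed graph is symmetric.
\end{proof}

A \emph{scan} of nonempty sets $U_1,\dots,U_s$, with $s\le3n$, performs a prescribed operation on each set in turn. For all $t<t'$, it relaxes the arcs from $U_t$ to $U_{t'}$ between the two operations. To implement it, scan the first half, relax from its union to the union of the second half, and scan the second half. Apart from the operations, this costs $\tO(\sum_t|U_t|)$ queries.

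\subsection{Distances from a hierarchy of covers}

Assume for now that all lengths are positive. Fix an integer $1\le L=O(\log n)$ and put
\[
\gamma=\frac1{16L\lceil1+\log_{16/15}(3n)\rceil},\qquad \alpha=2+2\lceil20\ln(10n)/\gamma\rceil=O(\log^3n).
\]
A sequence of sets \emph{covers} a walk if the vertex sequence of the walk can be cut into consecutive nonempty pieces that lie in sets of strictly increasing index.

\begin{defn}
A \emph{hierarchy of height $k\le L$} consists of sequences $\cC_0,\dots,\cC_k$, each of at most $3n$ nonempty subsets of $V$, called clusters. The sequence $\cC_0$ lists the singletons. Let $G_0=G$. Let $G_i$ be $G_{i-1}$ together with a \emph{shortcut} $u\to v$ of length $\alpha2^i$ for all distinct $u,v$ that share a cluster of $\cC_i$. For $1\le i\le k$ we require:
\begin{itemize}
\item[(H1)] $\dist_G(u,v)\le\alpha2^i$ whenever $u,v$ share a cluster of $\cC_i$;
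\item[(H2)] $\cC_i$ covers every walk in $G_{i-1}$ of length less than $2^i$.
\end{itemize}
Let $\nu_k(v)\ge1$ be the product, over $i\le k$, of the number of clusters of $\cC_i$ that contain $v$.
\end{defn}

By (H1), $G_k$ and $G$ have the same distances. Shortcuts of level $i$ or higher are longer than $2^i$, so (H2) also holds for walks in $G_k$. Relaxing shortcuts needs no queries. Reversing every $\cC_i$ gives a hierarchy for the reversed graph.

\begin{lem}[Exact search]\label{lem:search}
Suppose we have a hierarchy of height $k$, a set $S\subseteq V$, and labels $\delta_0\colon S\to\mathbb Z_{\ge0}\cup\{\infty\}$. Let $d(v)=\min_{u\in S}(\delta_0(u)+\dist_{G_k[S]}(u,v))$. We can find all $v$ with $d(v)\le\alpha2^k$, and their values $d(v)$, with $\tO(\nu_k(S))$ queries.
\end{lem}
\begin{proof}
All relaxations take place in $G_k[S]$ and start from $\delta_0$, so labels never drop below $d$.

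\emph{An approximate search.} For $U\subseteq S$, let $\textsc{Sweep}_0(U)$ do nothing. For $1\le i\le k$, let $\textsc{Sweep}_i(U)$ scan the nonempty sets $U\cap C$, $C\in\cC_i$. Its operation on $U\cap C$ is to relax the shortcuts inside this set and then run $\textsc{Sweep}_{i-1}(U\cap C)$. Since $\sum_C\nu_{i-1}(U\cap C)=\nu_i(U)$, the sets scanned at any one depth have total size at most $\nu_i(U)$. The cost is therefore $\tO(\nu_i(U))$.

Let $\delta$ and $\delta'$ be the labels before and after the sweep. We claim that
\begin{equation}\label{eq:sweep}
\delta'(v)\le\delta(u)+2\alpha x\quad\text{if $G_k[U]$ has a walk from $u$ to $v$ of length }x<2^i.
\end{equation}
For $i=0$ the walk is a single vertex. For $i\ge1$, cut it into pieces by (H2). A piece of length at least $2^{i-1}$ is crossed by a shortcut at most $2\alpha$ times as long. A shorter piece is handled by induction. The scan relaxes the arcs between pieces in the right order, which proves \eqref{eq:sweep}.

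\emph{The exact search.} The procedure $\textsc{Settle}(U,t,i)$ finds the vertices with $d(v)\in[t,t+2^i)$ and their values. It assumes that $U$ contains all these vertices and none with $d(v)<t$. It also assumes that all arcs into $U$ from vertices with $d(v)<t$ have been relaxed using exact labels.

If $U$ is empty or $i=0$, it returns the vertices of $U$ with label $t$. This is correct because lengths are positive. Otherwise it runs $\textsc{Sweep}_i(U)$ on a copy of the labels, and keeps the set $U'$ of vertices whose copy ends below $t+2\alpha2^i$. It calls $\textsc{Settle}(U',t,i-1)$, obtaining a set $Z$, relaxes from $Z$ to $U'\setminus Z$, and calls $\textsc{Settle}(U'\setminus Z,t+2^{i-1},i-1)$.

For correctness we must show that $U'$ contains each $v$ with $d(v)\in[t,t+2^i)$. On a path attaining $d(v)$, let $u$ be the first vertex with $d(u)\ge t$. Its label is exact, and the rest of the path lies in $U$. By \eqref{eq:sweep}, the copied label of $v$ ends at most at $d(u)+2\alpha(d(v)-d(u))<t+2\alpha2^i$.

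For $t=0,2^k,\dots,\alpha2^k$ we call $\textsc{Settle}(U,t,k)$ on all unsettled vertices, and then relax from the newly settled vertices to the rest. A vertex kept in $U'$ by a call $(t,i)$ satisfies $t\le d(v)<t+2\alpha2^i$, where $t$ is a multiple of $2^i$. So it is kept at most $2\alpha$ times for each $i$, and takes part in $O(\alpha L)$ calls overall. A call costs $\tO(\nu_k(U))$ apart from recursion, and the bound follows.
\end{proof}

\subsection{Building the hierarchy}

\begin{lem}[Construction]\label{lem:build}
Given $\omega\colon V\to[1,\infty)$ with $\omega(V)\le2N$, we can build a hierarchy of height $L$ with $\sum_v\omega(v)\nu_L(v)\le\frac54\omega(V)$, using $\tO(N)$ expected queries.
\end{lem}
\begin{proof}
Suppose height $k<L$ has been reached. Give $v$ the \emph{mass} $m(v)=\omega(v)\nu_k(v)$; inductively $m(V)\le3N$. Put $h=2^{k+1}$ and $D=\alpha2^k$. We show how to \emph{split} a nonempty $U\subseteq V$, with $\tO(m(U))$ expected queries, into possibly overlapping subsets $(U_1,U_2,U_3)$ such that
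\begin{itemize}
\item[(i)] $(U_1,U_2,U_3)$ covers all walks in $G_k[U]$ of length less than $h$;
\item[(ii)] $\dist_G(u,v)\le2D$ for $u,v\in U_2$;
\item[(iii)] $m(U_1),m(U_3)\le\frac{15}{16}m(U)$ and $m(U_1)+m(U_2)+m(U_3)\le(1+\gamma)m(U)$.
\end{itemize}
We obtain $\cC_{k+1}$ by splitting $V$, keeping $U_2$ as a cluster, and recursively replacing $U_1$ and $U_3$, omitting empty sets. Conditions (H1) and (H2) follow from (ii) and (i). The recursion has depth at most $1/(16\gamma L)$, and each depth multiplies the total mass by at most $1+\gamma$. Over all $L$ levels the mass grows by a factor at most $e^{1/16}<5/4$. This gives the mass bound, the bound on the number of clusters, and the query bound.

\emph{The split.} Distances and balls now refer to $G_k[U]$. Sample $\Theta(\log n)$ pivots independently with probability proportional to mass. Compute their in-balls and out-balls of radius $D$ by Lemma~\ref{lem:search}. Call $v$ \emph{out-light} if its out-ball of radius $D$ contains at most half of the samples, and define \emph{in-light} likewise. Draw independent radii $\varrho_v\in\mathbb Z_{\ge0}$ with $\Pr[\varrho_v\ge t]=(1-\gamma/(20h))^t$. Start again if some $\varrho_v$ exceeds $D-h$.

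List the out-light vertices in a fixed order. For a prefix of the list, let $A$ be the union of its out-balls with radii $\varrho_v$, and $A^+$ the union with radii $\varrho_v+h$. One search, with labels $D-h-\varrho_v$ on the prefix, finds both sets. By binary search take the shortest prefix with $m(A^+)\ge m(U)/8$, or the whole list if there is none. Define $B,B^+$ in the same way from the in-balls of in-light vertices. Use the first applicable line of
\[
(U_1,U_2,U_3)=\begin{cases}
(U\setminus A,\ \varnothing,\ A^+)&\text{if }m(A^+)\ge m(U)/8,\\
(B^+,\ \varnothing,\ U\setminus B)&\text{if }m(B^+)\ge m(U)/8,\\
(B^+\setminus A,\ U\setminus(A\cup B),\ A^+)&\text{otherwise.}
\end{cases}
\]
Start again if (iii) fails.

A walk shorter than $h$ stays in $A^+$ from its first visit to $A$ onward, and lies in $B^+$ up to its last visit to $B$. This gives (i); in the third case, apply the second observation to the part of the walk before it enters $A$. No vertex of $U_2$ is light in either direction. So for $u,v\in U_2$, some pivot lies in both the out-ball of $u$ and the in-ball of $v$. This gives (ii).

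\emph{Success probability.} With probability at least $9/10$, no radius is too large. By Hoeffding's inequality, with probability at least $9/10$ the radius-$D$ ball of every light vertex, in its light direction, has mass at most $\frac34m(U)$.

Call $x$ \emph{marginal} for a direction if some enlarged ball of the full list contains $x$, and the first such ball does not contain $x$ before enlargement. By memorylessness this has probability at most $\gamma/20$. By Markov's inequality, with probability at least $9/10$ the marginal masses of the two directions sum to at most $\gamma m(U)$. Every vertex of $A^+\setminus A$ or $B^+\setminus B$ is marginal, whichever prefixes were chosen.

Suppose all three events hold. Then the second part of (iii) holds. In the first case, minimality of the prefix gives $m(A^+)\le\frac78m(U)$, and $m(U\setminus A)\le(\frac78+\gamma)m(U)$. The second case is symmetric. In the third case both outer sets have mass below $m(U)/8$. So an attempt succeeds with probability at least $7/10$, and it uses $O(\log n)$ searches.
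\end{proof}

\begin{lem}[Nonnegative lengths]\label{lem:sssp}
For nonnegative lengths and integer labels of absolute value $n^{O(1)}$, all values $\min_u(\delta(u)+\dist_G(u,v))$ can be computed with $\tO(N)$ expected queries.
\end{lem}
\begin{proof}
Shift the labels to be nonnegative, and use lengths $n\ell+1$ and labels $n\delta$. Apply Lemmas~\ref{lem:build} and~\ref{lem:search} with $\omega=1$ and $2^L$ above every label. A path has fewer than $n$ arcs, so dividing by $n$ and rounding down gives the answer for the shifted labels.
\end{proof}

\subsection{Negative lengths and short cycles}

\begin{lem}[Feasible potentials]\label{lem:negative}
Suppose all lengths are at least $-n^{O(1)}$. With $\tO(N)$ expected queries we can either find an integer feasible potential of absolute value $n^{O(1)}$, or correctly report that a negative cycle exists.
\end{lem}
\begin{proof}
\emph{One scaling step.} Suppose $\ell\ge-2B$ for a positive integer $B\le n^{O(1)}$, and suppose first that there is no negative cycle. We find a feasible potential for $\ell+B$. Build a hierarchy for the positive lengths $\ell+3B$, with $\omega=1$ and $2^L\ge nB$.

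Call $U$ \emph{$i$-short} if every path in $G[U]$ of nonpositive $(\ell+B)$-length has $(\ell+3B)$-length at most $2\alpha2^i$. Such a path with $k$ arcs has $\ell$-length at most $-kB$ and $(\ell+3B)$-length at most $2kB$. Hence $V$ is $L$-short. If the path lies in a cluster of $\cC_i$, then (H1) gives a return path of $\ell$-length at most $\alpha2^i$, so $kB\le\alpha2^i$. Hence subsets of these clusters are $i$-short.

Starting with $(U,i)=(V,L)$, we recursively compute the feasible potential $\phi_U(v)=\min_{u\in U}\dist_{G[U]}(u,v)$ for the lengths $\ell+B$. At $i=0$ the set is a singleton and $\phi_U=0$. For $i\ge1$, first solve $(U\cap C,i-1)$ for each $C\in\cC_{i-1}$ meeting $U$. Then set all labels to zero and repeat the following $4\alpha+1$ times: scan the sets $U\cap C$, and then relax all arcs of $G[U]$. The operation on $U\cap C$ replaces each label there by $\min_u(\delta(u)+\dist_{G[U\cap C]}(u,v))$. It is implemented by Lemma~\ref{lem:sssp} after applying the potential $\phi_{U\cap C}$.

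Since $U$ is $i$-short, a path attaining $\phi_U(v)$ can be cut greedily into at most $4\alpha+1$ segments of $(\ell+3B)$-length less than $2^{i-1}$, joined by single arcs. By (H2), one repetition handles one segment and the following arc. So the final labels equal $\phi_U$. The sets at each depth have total size at most $\nu_L(V)=O(N)$, so the step costs $\tO(N)$ expected queries.

To allow negative cycles, we check each computed potential for feasibility by Lemma~\ref{lem:relax}, and check that labels stay at least $-nB$. No check fails unless a negative cycle exists, so on a failure we stop and report one. The query bound is unaffected.

\emph{Scaling.} Multiply the input lengths by $n+1$. Apply the step with $B$ running through decreasing powers of two down to $1$, each time applying the potential found. After $O(\log n)$ steps we have an integer potential $\pi$ of absolute value $n^{O(1)}$ with $\pi(v)-1\le\pi(u)+(n+1)\ell(u,v)$ on every arc. Add a constant so that no $\pi(v)$ is divisible by $n+1$. Dividing the inequality by $n+1$ and rounding down shows that $\lfloor\pi/(n+1)\rfloor$ is feasible.
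\end{proof}

\begin{lem}[Short cycles]\label{lem:girth}
Suppose all lengths are nonnegative, and let $\mu(v)$ be the least length of a cycle through $v$. With $\tO(N)$ expected queries we can find $0\le\hat\mu\le\mu$ such that $\mu(v)\le\kappa\hat\mu(v)$ whenever $\hat\mu(v)\le2rR$, where $\kappa=O(\log^3n)$.
\end{lem}
\begin{proof}
Use the lengths $n^2\ell+1$, and let $\mu'(v)$ be the least cycle length through $v$ for them. Take the least $L$ with $2^L>4n^2rR$, and set $\kappa=8\alpha$.

Consider a hierarchy of height $L$ with $\nu_L(v)=1$, so that $v$ lies in exactly one cluster per level. Let $i$ be the largest level at which this cluster is $\{v\}$, and put $g(v)=2^i$. A closed walk from $v$ to $v$ that is covered by $\cC_i$ must lie entirely in this cluster. Hence $g(v)\le\mu'(v)$. If $i<L$, then $v$ shares its cluster at level $i+1$ with another vertex, and (H1) gives $\mu'(v)\le4\alpha g(v)$.

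Let $Z\ne\varnothing$ be the set of vertices that have no value $g(v)$ yet. Apply Lemma~\ref{lem:build} with $\omega=1+(N/|Z|)\mathbf 1_Z$. Then $\sum_v\omega(v)(\nu_L(v)-1)\le N/2$, so at least half of $Z$ has $\nu_L(v)=1$. Thus $O(\log n)$ hierarchies give every vertex a value.

Set $\hat\mu(v)=0$ if $g(v)\le n$, and $\hat\mu(v)=g(v)/(2n^2)$ otherwise. If $\mu(v)=0$, then $g(v)\le\mu'(v)\le n$. If $\mu(v)\ge1$, then $n^2\mu(v)\le\mu'(v)\le2n^2\mu(v)$, and $g(v)>n$ because $4\alpha<n$. In this case $\hat\mu(v)\le\mu(v)$. If also $\hat\mu(v)\le2rR$, then $i<L$, so $\mu(v)\le8\alpha\hat\mu(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Two queries decide whether $Y$ is admissible. Suppose it is, so that $\hat w(Y)\ge\hat w(X)-r2^{-j}$. By \eqref{eq:inv} and (F1), $p(X)$ is within $rR2^{-j}$ of the maximum of $p$ over the bases of $M_1$, and likewise for $q$ and $M_2$. Hence the two corresponding shortfalls of $Y$ are nonnegative and sum to at most $3rR2^{-j}$. Every arc of $G_Y$ therefore has $(p,q)$-length at least $-3rR2^{-j}$.

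Split $c$ into $\lfloor\tau2^jp\rfloor$ and the remainder. Since $\|c-\tau2^j\hat w\|_\infty\le2R$, the resulting lengths are integers that are at least $-O(rRT)$. Apply Lemma~\ref{lem:negative} to $G_Y[U]$. By Proposition~\ref{prop:opt} this decides optimality, and the potential, extended by zero, gives $(p',q')$. Lemmas~\ref{lem:girth} and~\ref{lem:margin} give the estimates.
\end{proof}

\section{Algorithm for a single scaling phase}\label{sec:phase}

Fix an executed phase $j$, and abbreviate $c_\tau=c_{j,\tau}$ and $X_\tau=X_{j,\tau}$. Algorithm~\ref{alg:advance} requires that $m$ is a power of two, $|U|\le m$, and $Y_a$ is admissible and $c_a$-optimal on $U$. Within a call, the \emph{loss} of a basis $Z$ is $c_a(Y_a)-c_a(Z)$.

\begin{algorithm}[tbh]
\caption{$\textsc{Advance}(U,m,a,Y_a)$}\label{alg:advance}
\begin{algorithmic}[1]
\If{$m=1$ or $a=2T$} \Return $(Y_a,\dots,Y_{2T})$ with all entries equal to $Y_a$.\EndIf
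\State Obtain estimates $\hat\mu$ from $\textsc{Test}(U,c_a,Y_a)$.
\State Let $A$ consist of the $\min\{|U|,m/2\}$ elements of $U$ with the smallest estimates.
\State $h\gets\min_{e\in U\setminus A}\hat\mu(e)$.\Comment{$h=\infty$ if $A=U$}
\State $(Y_a,\dots,Y_{a'})\gets\textsc{Advance}(A,m/2,a,Y_a)$.
\State $(Y_{a'},\dots,Y_b)\gets\textsc{Advance}(A,m/2,a',Y_{a'})$.
\State Call $\tau\in(a,b]$ \emph{confirmed} if $Y_\tau$ has loss less than $h$ and $\textsc{Test}(U,c_\tau,Y_\tau)$ succeeds.
\State Find the first unconfirmed time $s$ by binary search. If there is none, \Return $(Y_a,\dots,Y_b)$.
\State Obtain estimates $\hat\mu'$ from $\textsc{Test}(U,c_{s-1},Y_{s-1})$.
\State $Y'\gets Y_{s-1}\triangle\{e\in U:\hat\mu'(e)\le\Delta\}$.
\If{$\textsc{Test}(U,c_s,Y')$ succeeds} \Return $(Y_a,\dots,Y_{s-1},Y')$.\EndIf
\State \Return $(Y_a,\dots,Y_{s-1})$.
\end{algorithmic}
\end{algorithm}

\begin{lem}[Correctness and cost of a call]\label{lem:advance}
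The basis returned for each time $\tau$ is admissible, agrees with $Y_a$ outside $U$, and is $c_\tau$-optimal on $U$. The call makes $\tO(m)$ expected queries, conditional on any state at its start.
\end{lem}
\begin{proof}
Consider only common bases that agree with $Y_a$ outside $U$. Let $Z,Z'$ be optimal among them at times $\tau<\tau'$, with $\tau\ge a$. Adding the two optimality inequalities gives $w_j(Z')\ge w_j(Z)$. In particular, optima at times after $a$ are admissible. Moreover,
\begin{equation}\label{eq:mono}
c_a(Z)-c_a(Z')=c_\tau(Z)-c_\tau(Z')+(\tau-a)(w_j(Z')-w_j(Z))\ge0.
\end{equation}
A basis of loss less than $h$ differs from $Y_a$ only in elements with $\hat\mu(e)\le\mu^U(e)<h$, and these all belong to $A$.

We use induction on $m$; for $m=1$ there is only one basis to consider. Suppose $\tau'$ is confirmed and $a<\tau<\tau'$. By \eqref{eq:mono}, every optimum on $U$ at time $\tau$ has loss less than $h$, and so agrees with $Y_a$ outside $A$. Since $Y_\tau$ is optimal on $A$, it is one of these optima, and $\tau$ is confirmed. Thus the confirmed times form a prefix, the binary search is valid, and the output is as claimed.

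Apart from its two recursive calls with parameter $m/2$, the procedure makes $O(\log n)$ tests on $U$. Its expected cost satisfies $Q(m)\le2Q(m/2)+\tO(m)$.
\end{proof}

We next measure the progress of a call. For good $\xi$ and integers $T\le a<b\le2T$, we say that $[a,b]$ \emph{exposes} $e$ if
\[
\mu_a(e)\le\kappa\,\bigl(c_a(X_a)-c_a(X_b)\bigr),
\]
where $\mu_a(e)$ is the margin $\mu^E(e)$ for $X_a$ and $c_a$. Intervals are \emph{non-overlapping} if their interiors are disjoint.

\begin{lem}[Progress of a call]\label{lem:progress}
Let $\xi$ be good. Suppose a call with parameter $m$ returns exactly $(X_a,\dots,X_b)$, with $b<2T$. Then $[a,b]$ contains non-overlapping intervals whose numbers of exposed elements sum to at least $m/2$.
\end{lem}
\begin{proof}
We use induction on $m$. For $m=1$ the hypothesis is never met. If all times are confirmed, both recursive calls meet the hypothesis, and we combine their intervals.

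Otherwise let $s$ be the first unconfirmed time. Then $A\ne U$, so $|A|=m/2$. Also $h>0$, since a zero estimate would mean a zero margin, contrary to (G1).

Some optimum $Z$ on $U$ at time $s$ has loss at least $h$. Indeed, if all had smaller loss, the argument of Lemma~\ref{lem:advance} would confirm $s$. The basis $Y_{s-1}=X_{s-1}$ has loss less than $h$, so $Z\ne X_{s-1}$. Using first $c_s(Z)\ge c_s(X_{s-1})$ and then the optimality of $X_{s-1}$,
\[
c_{s-1}(X_{s-1})-c_{s-1}(Z)\le w_j(Z)-w_j(X_{s-1})\le\frac{\xi(X_{s-1})-\xi(Z)}{s-1}\le\Delta .
\]
So every element of $X_{s-1}\triangle Z$ has $\hat\mu'(e)\le\Delta$. Conversely, an element with $\hat\mu'(e)\le\Delta$ lies in $X_{s-1}\triangle Z'$ for some $Z'$ within $\kappa\Delta$ of the optimum at time $s-1$. By (G2), $Z'=Z$. Hence $Y'=Z$, the final test succeeds, and the output ends at time $s$ with $Z$. By hypothesis $Z=X_s$.

It follows that $h\le c_a(X_a)-c_a(X_s)\le\xi(X_a)-\xi(X_s)\le2rR$. Every $e\in A$ has $\hat\mu(e)\le h$, and therefore $\mu_a(e)\le\mu^U(e)\le\kappa h$. So the single interval $[a,s]$ exposes all $m/2$ elements of $A$.
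\end{proof}

\section{Analysis of the number of queries}\label{sec:analysis}

For good $\xi$, let $\eta_j(e)$ be the largest number of non-overlapping intervals of phase $j$ that all expose $e$. By (G1), every top-level call returns the bases $X_\tau$. Lemma~\ref{lem:progress} therefore bounds the number of top-level calls in phase $j$ by
\begin{equation}\label{eq:calls}
1+\frac2n\sum_{e\in E}\eta_j(e).
\end{equation}
In particular, for good $\xi$ the algorithm terminates even without the limit of $n^2$ calls. We analyze this unlimited run; until it falls back, the actual run is a prefix of it.

Let $\OPT$ be the maximum of $\hat w$ over common bases, and let $\gap(Y)=\OPT-\hat w(Y)$. For $\zeta\in[0,2R]^E$ and real $t,\tau\ge0$, define, with maxima over common bases,
\[
\Phi_\zeta(t)=\max_Y\bigl(\zeta(Y)-t\gap(Y)\bigr),\qquad F_{j,\zeta}(\tau)=\max_Y\,(\tau w_j+\zeta)(Y).
\]
The function $\Phi_\zeta$ is the budget shared by the phases: it is nonincreasing and takes values in $[0,2rR]$. The function $F_{j,\zeta}$ is convex and piecewise linear, and
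\begin{equation}\label{eq:phi}
\Phi_\zeta(\tau2^j)-\tau r\ \le\ F_{j,\zeta}(\tau)-\tau2^j\OPT\ \le\ \Phi_\zeta(\tau2^j).
\end{equation}

\subsection{The number of exposures}

\begin{lem}[Total change of slope]\label{lem:slope}
Let $\sigma_j(\zeta)$ be the difference between the largest and smallest slopes of $F_{j,\zeta}$ on $[T,2T]$. Then $\sum_{j<J}T\sigma_j(\zeta)\le6rR$.
\end{lem}
\begin{proof}
The convex function $f(\tau)=F_{j,\zeta}(\tau)-\tau2^j\OPT$ has no positive slope. Its slopes after $T$ are at least $(f(T)-f(T/2))/(T/2)$. By \eqref{eq:phi},
\[
T\sigma_j(\zeta)\le2\bigl(\Phi_\zeta(T2^{j-1})-\Phi_\zeta(T2^j)\bigr)+2rT .
\]
The sum telescopes, and $JT\le R$.
\end{proof}

\begin{lem}[Exposures of one element]\label{lem:expose}
Fix $e$ and an integer $1\le K\le r$. There are random variables $\eta'_j(e)\ge0$ with $\sum_{j<J}\Ex[\eta'_j(e)]=\tO(r/K)$ such that, for good $\xi$,
\[
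\eta_j(e)\le O(K\log n)+\eta'_j(e).
\]
\end{lem}
\begin{proof}
Condition on all coordinates of $\xi$ except $\xi(e)$. Let $\zeta^0$ and $\zeta^1$ be $\xi$ with this coordinate replaced by $0$ and by $2R$. Fix $j$ and put
\[
F^0=F_{j,\zeta^0},\qquad F^1=F_{j,\zeta^1}-2R+\xi(e),\qquad z=F^1-F^0 .
\]
Both $F^0$ and $F^1$ are at most $F_{j,\xi}$. The first is at least the best value of a basis avoiding $e$, and the second is at least the best value of a basis containing $e$. Hence $F_{j,\xi}=\max\{F^0,F^1\}$ and $|z(a)|\le\mu_a(e)$. Note that $z-\xi(e)$ is a fixed function.

Cut $[T,2T]$ into $K$ blocks of equal length. In a non-overlapping family, fewer than $K$ intervals fail to lie in one block. For a block $I$, let $s_I$ be the increase of the slope of $F^0$ on $I$ plus that of $F^1$. The slopes of $z$ on $I$ differ from each other by at most $s_I$.

Suppose $\xi$ is good and $[a,b]\subseteq I$ exposes $e$. If $z$ has no zero in $[a,b]$, then $F_{j,\xi}$ equals $F^0$ throughout $[a,b]$ or equals $F^1$ throughout. Its slopes at $a$ and $b$ are $w_j(X_a)$ and $w_j(X_b)$. Using $c_b(X_b)\ge c_b(X_a)$, we get
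\[
c_a(X_a)-c_a(X_b)\le(b-a)\bigl(w_j(X_b)-w_j(X_a)\bigr)\le(b-a)s_I.
\]
Therefore
\begin{equation}\label{eq:expose}
z\text{ has a zero in }[a,b],\quad\text{or}\quad|z(a)|\le\kappa s_I(b-a).
\end{equation}
There are two kinds of block, and the kind does not depend on $\xi(e)$.

\emph{Steep blocks: some slope of $z$ on $I$ has absolute value above $(\kappa+1)s_I$.} Then all slopes on $I$ have the same sign and absolute value above $\kappa s_I$. Let $t_0$ minimize $|z|$ on $I$. At most two intervals of the family contain $t_0$. For any other, \eqref{eq:expose} gives $\kappa s_I|a-t_0|<|z(a)|\le\kappa s_I(b-a)$. This implies $a>t_0$ and $b-t_0>2(a-t_0)$. Since intervals have length at least one, the block contains $O(\log T)$ intervals of the family.

\emph{Flat blocks: all slopes of $z$ on $I$ have absolute value at most $(\kappa+1)s_I$.} For $0\le i\le\lceil\log_2T\rceil$, consider the nonempty cells $Q=I\cap[k2^i,(k+2)2^i]$, $k\in\mathbb Z$. Write $|Q|$ for the length of $Q$. Assign $[a,b]$ to the cell with $2^{i-1}<b-a\le2^i$ and $k2^i\le a<(k+1)2^i$. This cell contains $[a,b]$, and each cell receives at most two intervals of the family.

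Call $Q$ \emph{hit} if $|z|\le(2\kappa+1)s_I|Q|$ at its left endpoint. By \eqref{eq:expose}, every cell that receives an interval is hit. A cell is hit with probability $O(\kappa s_I|Q|+1)/\rho$. For each $i$ there are $O(|I|)$ cells, of total length at most $2|I|$. So the expected number of hit cells in $I$ is $O((\kappa s_I+1)|I|\log n)/\rho$.

Let $\eta'_j(e)$ be twice the number of hit cells in flat blocks. We have $\sum_Is_I|I|\le(T/K)(\sigma_j(\zeta^0)+\sigma_j(\zeta^1))$. By Lemma~\ref{lem:slope},
\[
\sum_{j<J}\Ex[\eta'_j(e)]=O(\log n)\Bigl(\frac{\kappa rR}{K\rho}+\frac{JT}{\rho}\Bigr)=\tO(r/K).\qedhere
\]
\end{proof}

\subsection{The number of executed phases}

Let $J_{\rm ex}$ be the number of executed phases if $\xi$ is good, and zero otherwise. Clearly $J_{\rm ex}\le J=\tO(\log(2W))$. The next lemma is needed only when $\log(2W)>r$.

\begin{lem}[Few phases are executed]\label{lem:skip}
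$\Ex[J_{\rm ex}]=O(r\log^2n)$.
\end{lem}
\begin{proof}
Let $X^*$ be a $\hat w$-optimal common basis with an optimal splitting $(p^*,q^*)$. Pair the elements of a common basis $Y$ with those of $X^*$ in order of $p^*$, and again in order of $q^*$. By (F2),
\begin{equation}\label{eq:pairs}
\text{the $2r$ differences $p^*(x^*)-p^*(y)$ and $q^*(x^*)-q^*(y)$ are nonnegative and sum to }\gap(Y).
\end{equation}
In particular, every arc of $G_Y$ has $(p^*,q^*)$-length at least $-\gap(Y)$. A \emph{spacing} is the difference between two consecutive distinct values of $p^*$ on $X^*$, or of $q^*$ on $X^*$. There are fewer than $2r$ spacings. If two values of $p^*$ (or of $q^*$) on $X^*$ differ by $d>0$, some spacing lies in $[d/r,d]$.

For good $\xi$, call $j<J$ \emph{critical} if $\gap(X_{j,T})>2^{-j}/4$. We count critical phases and noncritical executed phases separately.

\emph{Critical phases.} Here we fix $X^*,p^*,q^*$ independently of $\xi$. Let $S_j$ contain each $e$ such that $p^*(e)$ is at distance at least $2^{-j}/(16r)$ from all values of $p^*$ on $X^*$, or the same is true for $q^*$. By \eqref{eq:pairs}, a common basis meeting $S_j$ has gap at least $2^{-j}/(16r)$.

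Comparing $X_{j,T}$ with $X^*$ gives $\gap(X_{j,T})\le(2rR/T+r)2^{-j}$. If $j$ is critical, then one of the differences in \eqref{eq:pairs} for $Y=X_{j,T}$, say $d=p^*(x^*)-p^*(y)$, lies between $2^{-j}/(8r)$ and $n^{O(1)}2^{-j}$. If $y\notin S_j$, then some value of $p^*$ on $X^*$ is within $d/2$ of $p^*(y)$, so some spacing is within a factor $n^{O(1)}$ of $2^{-j}$. That happens for $O(r\log n)$ indices $j$. It remains to count the indices for which $X_{j,T}$ meets $S_j$.

Write $S_j=\{e_1,\dots,e_s\}$. Let $v_k$ be the maximum of $c_{j,T}$ over common bases avoiding $e_1,\dots,e_k$; note that $X^*$ is such a basis. Then $v_{k-1}-v_k=(\xi(e_k)-\theta_k)^+$, where the threshold $\theta_k$, possibly infinite, does not depend on $\xi(e_k)$. If an optimal basis meets $S_j$, and $e_k$ is the first element of $S_j$ in it, then $\xi(e_k)\ge\theta_k$. By \eqref{eq:tail}, some optimal basis meets $S_j$ with probability at most $\frac2\rho\Ex[v_0-v_s]+n^{-3}$.

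Choose $k_0=O(\log n)$ with $T2^{k_0}>32r^2R$. A basis $Y$ attaining $\Phi_\xi(T2^{j+k_0})$ has gap at most $2rR/(T2^{j+k_0})$, so it avoids $S_j$. Also $c_{j,T}(Y)\ge T2^j\OPT+\Phi_\xi(T2^{j+k_0})-rT$. With \eqref{eq:phi} this gives
\[
v_0-v_s\le\Phi_\xi(T2^j)-\Phi_\xi(T2^{j+k_0})+rT .
\]
The right side sums over $j<J$ to at most $2rRk_0+JrT$. Since $R/\rho=O(\log n)$ and $J=O(n^3)$, the expected number of critical phases is $O(r\log^2n)$.

\emph{Noncritical executed phases.} Fix a run with good $\xi$, and let $p_i$ be the vector $p$ at the start of phase $i$. Now take $X^*$ to be the final basis of this run. Its exchange graph has no negative cycle, and its lengths are at least $-R2^{-J}$. Shortest path lengths give a feasible potential of absolute value at most $nR2^{-J}$. By Lemma~\ref{lem:state}, the resulting optimal splitting satisfies $\|p^*-p_i\|_\infty\le n^{O(1)}2^{-i}$ for all $i$.

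Let $j$ be a noncritical executed phase. Let $i\le j$ be the index following the previous executed phase, or $0$ if there is none. Then $H$ is the envelope built from $X=X_{j,T}$ and $p_i$. Since phase $j$ is not skipped, some arc of $H$ has $(p^*,q^*)$-length below $-2^{-j}$. By symmetry, suppose it is $x\to e$ with $x\in X$.

By the definition of the envelope, $G_X$ has an arc $x'\to e$ with $p_i(x')\le p_i(x)$. This arc has $(p^*,q^*)$-length at least $-\gap(X)\ge-2^{-j}/4$. Hence
\[
\tfrac34\,2^{-j}<p^*(x')-p^*(x)\le n^{O(1)}2^{-i}.
\]
By \eqref{eq:pairs}, replacing $x$ and $x'$ by their partners in $X^*$ changes this difference by at most $2^{-j}/4$. So some spacing $d$ satisfies $i-O(\log n)\le\log_2(1/d)\le j+O(\log n)$. The ranges $\{i,\dots,j\}$ of different executed phases are disjoint. Each spacing therefore accounts for $O(\log n)$ phases, which gives $O(r\log n)$ in total.
\end{proof}

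\subsection{The overall algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The output is always optimal, by Lemma~\ref{lem:state} and the correctness of the fallback.

Let $\Lambda=\min\{r,\log_2(2W)\}$ and $K=\lceil\sqrt{r/\Lambda}\rceil$. Lemma~\ref{lem:skip} and the bound $J_{\rm ex}\le J$ give $\Ex[J_{\rm ex}]=\tO(\Lambda)$. Let $C$ be the number of top-level calls in the unlimited run if $\xi$ is good, and zero otherwise. Summing \eqref{eq:calls} over the executed phases and applying Lemma~\ref{lem:expose},
\[
\Ex[C]\le O(K\log n)\,\Ex[J_{\rm ex}]+\frac2n\sum_{e\in E}\sum_{j<J}\Ex[\eta'_j(e)]=\tO(K\Lambda+r/K)=\tO(\sqrt{r\Lambda}).
\]

Skipped phases make no queries. Each top-level call, test and envelope costs $\tO(n)$ expected queries conditional on the history before it. The number of top-level tests and envelopes is at most a constant times one plus the number of top-level calls. For good $\xi$, the fallback is used only if $C\ge n^2$, in which case its $O(n^3)$ queries are $O(nC)$. Thus good perturbations contribute $\tO(n(1+\Ex[C]))$ to the expected number of queries.

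For any other $\xi$, the limit on calls bounds the expected cost by $\tO(n^3)$. By Lemma~\ref{lem:good}, these perturbations contribute $\tO(n)$. The total is $\tO(n\sqrt{r\Lambda})$.
\end{proof}

\begin{thebibliography}{CDHP20}
\small
\bibitem[ABC+24]{abc} V.~Ashvinkumar, A.~Bernstein, N.~Cao, C.~Grunau, B.~Haeupler, Y.~Jiang, D.~Nanongkai, and H.-H.~Su. Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. In \emph{ESA}, 2024.
\bibitem[BBMN21]{bbmn} J.~Blikstad, J.~van den Brand, S.~Mukhopadhyay, and D.~Nanongkai. Breaking the quadratic barrier for matroid intersection. In \emph{STOC}, 2021.
\bibitem[BCG86]{bcg} C.~Brezovec, G.~Cornu\'ejols, and F.~Glover. Two algorithms for weighted matroid intersection. \emph{Math. Program.}, 36, 1986.
\bibitem[Bli21]{blikstad} J.~Blikstad. Breaking $O(nr)$ for matroid intersection. In \emph{ICALP}, 2021.
\bibitem[BNW22]{bnw} A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. In \emph{FOCS}, 2022.
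\bibitem[BT24]{bt} J.~Blikstad and T.-W.~Tu. Efficient matroid intersection via a batch-update auction algorithm. arXiv:2410.14901, 2024.
\bibitem[CDHP20]{cdhp} Y.-J.~Chang, V.~Dani, T.~P.~Hayes, and S.~Pettie. The energy complexity of BFS in radio networks. arXiv:2007.09816, 2020.
\bibitem[CLS+19]{clssw} D.~Chakrabarty, Y.~T.~Lee, A.~Sidford, S.~Singla, and S.~C.~Wong. Faster matroid intersection. In \emph{FOCS}, 2019.
\bibitem[EN26]{en} A.~Ene and H.~L.~Nguyen. A faster scaling algorithm for maximum weight matroid intersection. arXiv:2611.15822, 2026.
\bibitem[Epp94]{eppstein} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J. Algorithms}, 17, 1994.
\bibitem[Fra81]{frank} A.~Frank. A weighted matroid intersection algorithm. \emph{J. Algorithms}, 2, 1981.
\bibitem[FT87]{ft} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica}, 7, 1987.
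\bibitem[FZ95]{fz} S.~Fujishige and X.~Zhang. An efficient cost scaling algorithm for the independent assignment problem. \emph{J. Oper. Res. Soc. Japan}, 38, 1995.
\bibitem[GT89]{gt89} A.~V.~Goldberg and R.~E.~Tarjan. Finding minimum-cost circulations by canceling negative cycles. \emph{J. ACM}, 36, 1989.
\bibitem[GT24]{gt24} M.~Ghaffari and A.~Trygub. A near-optimal low-energy deterministic distributed SSSP with ramifications on congestion and APSP. arXiv:2409.15470, 2024.
\bibitem[HJS25]{hjs25} B.~Haeupler, Y.~Jiang, and T.~Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551, 2025.
\bibitem[HJS26]{hjs26} B.~Haeupler, Y.~Jiang, and T.~Saranurak. DAG projections: Reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.
\bibitem[HK26]{hk} C.-C.~Huang and Y.~Kobayashi. Auction-based algorithms for matroid intersection: Near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685, 2026.
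\bibitem[HKK19]{hkk} C.-C.~Huang, N.~Kakimura, and N.~Kamiyama. Exact and approximation algorithms for weighted matroid intersection. \emph{Math. Program.}, 177, 2019.
\bibitem[Li25]{li} J.~Li. Deterministic padded decompositions and negative-weight shortest paths. Preprint, 2025.
\bibitem[LSW15]{lsw} Y.~T.~Lee, A.~Sidford, and S.~C.~Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.
\bibitem[MVV87]{mvv} K.~Mulmuley, U.~V.~Vazirani, and V.~V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 7, 1987.
\bibitem[Ngu19]{nguyen} H.~L.~Nguyen. A note on Cunningham's algorithm for matroid intersection. arXiv:1904.04129, 2019.
\bibitem[Sch03]{schrijver} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem[SI95]{si} M.~Shigeno and S.~Iwata. A dual approximation approach to weighted matroid intersection. \emph{Oper. Res. Lett.}, 18, 1995.
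\bibitem[ST04]{st} D.~A.~Spielman and S.-H.~Teng. Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{J. ACM}, 51, 2004.
\bibitem[SVV09]{svv} D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda. Adaptive simulated annealing: A near-optimal connection between sampling and counting. \emph{J. ACM}, 56, 2009.
\bibitem[Ter26]{terao} T.~Terao. A faster auction algorithm for weighted matroid intersection. arXiv:2610.00920, 2026.
\bibitem[Tu22]{tu} T.-W.~Tu. Subquadratic weighted matroid intersection under rank oracles. In \emph{ISAAC}, 2022.
\end{thebibliography}
\end{document}
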